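# Fully-dynamic Minimum-Genus Embedding in Optimal Logarithmic Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed g, we give a deterministic algorithm that maintains whether a graph has Euler genus at most g, in amortized O(log n) time per edge insertion or deletion. While the answer is yes, it also maintains the exact Euler genus and an embedding that attains it. The time matches the cell-probe lower bound for every g. The best published algorithm [Holm, Rotenberg, 2020] treats planarity, the case g = 0, in amortized O(log³ n) time.

## 1 Introduction

Planarity can be tested in linear time [11], and so can embeddability in any fixed surface [14]. La Poutré [13] solved incremental planarity testing in inverse-Ackermann amortized time. For the fully-dynamic problem, Galil, Italiano and Sarnak [6] obtained O(n^{2/3}) time per update, and Eppstein, Galil, Italiano and Spencer [5] obtained O(√n). Holm and Rotenberg [10] reached amortized O(log³ n) by performing O(log n) local changes to an embedding, called flips, in O(log² n) time each.

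A related line of work maintains a given embedding [9, 12]. Eppstein [4] does this on arbitrary surfaces and keeps track of the genus of that embedding, which need not be the genus of the graph. We know of no published polylogarithmic bound for testing Euler genus at most g when g ≥ 1.

Pătraşcu and Demaine [15] proved an amortized Ω(log n) lower bound for dynamic planarity testing. Adding g disjoint copies of K₅ extends it to every g. In this paper we match that bound.

### 1.1 Maintaining an embedding of minimum genus

The *Euler genus* of a closed connected surface is 2 − χ, where χ is its Euler characteristic. The Euler genus of a graph is the least Euler genus of a surface it embeds in, summed over its components. Thus g = 0 is planarity. For odd g, Euler genus at most g means embeddability in the surface with g crosscaps.

Embeddings are stored without an orientation. Given an edge, one of its ends and one of its sides, a *neighbor query* returns the next edge there.

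**Results.** Graphs are simple, have n vertices and start with no edges. Initialization takes O(n) time. All constants may depend on g.

**Theorem 1.** *For every fixed g, a deterministic data structure maintains an arbitrary graph under edge insertions and deletions in amortized O(log n) time. In O(1) time it reports the Euler genus, or that this exceeds g. In the former case it answers neighbor queries in an embedding of minimum Euler genus in O(1) time. For g = 0 it embeds every planar component, and reports whether the component of a given vertex is planar in worst-case O(log n) time.*

This follows from the version that rejects edges.

**Theorem 2.** *For every fixed g, a deterministic data structure maintains a graph of Euler genus at most g, its Euler genus, and an embedding attaining it. Insertions that would exceed g are rejected. Updates take amortized O(log n) time, and neighbor queries take worst-case O(1) time.*

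Compatibility of an edge is tested by inserting and deleting it. For g = 0, the only bound weaker than in [10] is the component query, which takes O(log n / log log n) time there.

The proof has two parts. The first is a re-embedding lemma: an embedding of bounded genus can be made optimal by a bounded number of chains of flips and a bounded number of other changes. The second is a hierarchy of O(log n) geometrically shrinking summaries of the current embedding. Each costs amortized constant time per update and preserves the best possible improvement in genus. The last summary has constant size, so we optimize it by exhaustive search.

The hierarchy follows the general plan of sparsification [5], with rebuilding in the style of Bentley and Saxe [1]. Chains of flips are taken from the planar theory in [3, 10].

### 1.2 Article outline

Section 2 sets up terminology and states the re-embedding lemma, whose proof is deferred to Section 7. Section 3 defines and analyzes the hierarchy. Section 4 proves Theorem 2, using a connectivity structure given in Section 6. Section 5 derives Theorem 1.

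## 2 Preliminaries

**Systems and gluings.** We use the standard description of embeddings by flags. A *polygon* of *size* d and *length* 2d is a disc whose boundary is divided by 2d points, called *flags*, into arcs, called *sectors*. These are alternately *face sectors* and *vertex sectors*, and each vertex sector is labelled by a vertex. A polygon of size 2 is a *band*. A *system* is a finite set of polygons, connected through their common vertices.

A *gluing* is a perfect matching of the flags, whose pairs are called *corners*, such that the sectors of each vertex form a single cycle with the corners at their flags. Draw an arc for each corner and fill each of these cycles with a vertex disc. Fill each cycle of face sectors and corners with a disc, called a *face*. The result is a closed surface with

χ = #vertices + #polygons + #faces − #corners.

Its Euler genus is 2·#components − χ. A gluing is *optimal* if it has the most faces. A graph is a system with one band per edge, and its gluings are its cellular embeddings.

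The *vertex-face graph* Q has the vertices and faces as nodes and the corners as edges. Its faces correspond to the polygons. Accordingly, we also view a polygon as a cycle whose nodes are its sectors.

**Redrawing.** A drawing of the polygons and vertex discs of a connected system in a surface Σ defines a gluing with χ ≥ χ(Σ). In particular, a subsystem inherits a gluing of no larger Euler genus. *Reflecting* a band exchanges its two face sectors and preserves χ.

**Coarsening.** Let S be a set of corners in a glued system N. The corners of S cut the vertices and faces they meet into intervals. These intervals are the sectors of a glued system N[S], whose vertex-face graph is the subgraph of Q formed by S. Write χ(S) for its Euler characteristic. Its Euler genus is at most that of N.

Any other gluing of N[S] extends to N by keeping the corners outside S. The number of faces changes by the same amount in both systems. We call this *regluing S*.

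**Bridges.** For a vertex set W, a *W-bridge* is a maximal set of polygons connected through vertices outside W. Its vertices in W are its *attachments*.

**Nooses and flips.** Consider a connected system with a planar gluing. A *noose* is a closed curve that avoids the polygons and crosses corners four times. It traces a closed walk F, s, F′, t in Q, where F and F′ are faces. We allow s = t, and a corner may be crossed twice.

To *flip* a simple noose, cut the sphere along it and glue it back by the reflection that preserves each vertex segment and exchanges the face segments. This re-pairs only flags of crossed corners.

A *chain* from a polygon p to a polygon q consists of distinct faces F₀, …, F_m and disjoint simple nooses C₁, …, C_m such that:

- C_j passes through F_{j−1} and F_j and separates p from q;
- among these faces, exactly F₀ is incident to p and exactly F_m is incident to q;
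- no three nooses pass through the same two distinct vertices.

The nooses are nested in this order, so a vertex on two of them lies on all those between. Flipping consecutive nooses preserves the number of faces and creates one face that runs across all of them and meets all their vertices.

**Tubes.** Now let γ be a gluing on any surface. A *tube* is a set U of polygons together with two new polygons p, q of size at most 2, called *caps*, a planar gluing of U ∪ {p, q}, and a chain from p to q. The corners within U must be those of γ. Every vertex that U shares with the rest of the system must lie on a cap.

The *nooses of the tube* are C₂, …, C_{m−1}. Their faces and corners belong to γ. Flipping an even number of consecutive ones gives a gluing of the whole system with the same number of faces. This includes a vertex on both caps, where it exchanges intervals between the two runs of sectors of U.

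**Lemma 3 (re-embedding).** *For every h there is k with the following property. Let γ be a gluing of N of Euler genus at most h. There are a corner set D, at most k disjoint tubes in N[D], and at most k special corners, such that some optimal gluing arises from γ by flipping all nooses of the tubes and changing the mates of flags of special corners. Every corner with exactly one flag in a tube is special. No special corner lies strictly between two nooses of a tube.*

**Folding.** The next lemma is a bipartite form of the characterization of planar retractions to a cycle by Quilliot [16] and Haney et al. [8].

**Lemma 4.** *Let H be a connected bipartite plane multigraph whose outer face is bounded by a cycle Z of length ℓ. The following are equivalent.*

1. *H folds onto Z, that is, some homomorphism H → Z fixes Z.*
2. *No connected subgraph containing Z has all its inner faces shorter than ℓ.*
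3. *Some inner face is enclosed by no cycle shorter than ℓ.*

*Proof.* (1 ⇒ 2) The image of a closed walk shorter than ℓ winds zero times around Z. The winding numbers of the inner faces sum to one.

(2 ⇒ 3) For a set A of inner faces, let d(A) count the edges with exactly one side in A. If 3 fails, sets with d < ℓ cover the inner faces. Since d(A∖A′) + d(A′∖A) ≤ d(A) + d(A′), they can be made disjoint. Split them into sets connected in the dual, and let each absorb the sets it surrounds. Neither step increases d. Their boundaries now contradict 2.

(3 ⇒ 1) Let w(a) be the signed number of crossings of a directed edge a with a dual path from that face to the outside. By 3, the arc lengths 1 − ℓw(a) give no negative cycle. Let π be the distance from a node of Z. For each arc xy, the number π(y) − π(x) + ℓw(xy) is odd and lies in [−1, 1]. Around Z these numbers sum to ℓ, so they all equal 1 there. Hence π mod ℓ is a folding. ∎

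## 3 Analyzing the cost of the hierarchy

Put h = g + 2 and take k from Lemma 3. We choose sufficiently large constants c, B, K and R, in this order. Let L = ⌈log₂ n⌉.

We maintain a gluing of the graph and corner sets S₀ ⊇ S₁ ⊇ … ⊇ S_L, where S₀ contains all corners. Each flag stores its mate and, for each level containing it, the two flags next to it on its polygon of that level.

### 3.1 Settled levels

Fix i ≥ 1 and work in N[S_{i−1}]. The corners of S_i and their end nodes are *visible*. All other corners and nodes are *hidden*. In this section, polygons and sectors are those of N[S_i].

Let Γ_i be the graph whose nodes are the hidden nodes and the sectors. Its edges are the hidden corners and the edges of the polygons. The *load* of a node is its number of hidden corners. A node is *overloaded* if its load exceeds 5B.

The *components* of a set X of hidden corners are its classes under connection through hidden nodes. Its *feet* are the sectors it meets. Suppose every component has a foot, and make the corners visible one at a time, starting from the feet. A corner that adds a node or splits a polygon preserves χ, and any other corner lowers it. So χ(S_i ∪ X) = χ(S_i) exactly when X subdivides the polygons as plane graphs.

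We call X *flat* if this equality holds and each of these plane graphs folds onto its polygon. A *patch* is a set of at most c hidden corners in which every component has a foot.

**Lemma 5.** *A patch that is not flat has a subset whose addition to S_i either lowers χ(S_i), or splits one polygon into at most c + 1 shorter polygons. If loads are bounded, we can test flatness and find this subset in constant time.*

*Proof.* Suppose two feet of a component are not within distance c on a common polygon. A path between them then lowers χ or splits a polygon into two shorter ones.

Otherwise, the feet of each component lie on an arc of length at most 2c, and components with disjoint arcs do not interlace. If the patch lowers χ, take all of it. If not, some component does not fold, and Lemma 4 gives the subset.

A folding stays within distance c of a foot. Each new polygon either lies near the feet or differs in length from the old one by a known amount. So it suffices to inspect O(c) sectors around the feet. ∎

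Adding such a subset is a *cut*. To *relieve* an overloaded node of load d, make at most 2d/B of its corners visible, so that its resulting sectors have load at most B.

An *adjustment* is a regluing of at most K hidden corners that:

- preserves the polygons, the number of hidden faces and the load of each face sector;
- keeps each hidden flag at a visible vertex in its vertex sector, except that flags may move within a polygon of length at most 8.

A *defect* is a possibly empty adjustment after which some node is overloaded or some patch is not flat, all inside a ball of radius R in Γ_i. A level without defects is *settled*. To settle a level, we repeatedly perform the adjustment of a defect and then relieve or cut. Overloaded nodes always go first.

An adjustment at level i preserves N[S_i], and hence all higher levels. Regluing S_i leaves Γ_j unchanged for every j ≤ i. Thus settling a level never unsettles a lower one.

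### 3.2 Phases

Level i works in *phases* of 2^{L−i} operations. Each operation names at most four corners. For i = 1, …, L in turn, we:

1. empty S_i if a new phase begins;
2. add the named corners to S_i;
3. settle level i.

The operation may then insert or remove a band whose corners all lie in S_L, and reglue S_L. This only adds or removes an isolated polygon in each Γ_i. The Euler genus will never exceed h.

**Lemma 6.** *Consider t ≥ 1 operations from the start of a phase of level i. Let a be the initial size of S_{i−1} plus the number of corners entering it. At most c₁(t + a/B) corners enter S_i, where c₁ does not depend on B, K or R. The time spent on level i is O(t + a).*

*Proof.* **Cuts.** Write x⁺ = max(x, 0) and define

f(ℓ) = (c+2)^{2c+2}(ℓ − 2c − 1)⁺ + (c+2)^{min(ℓ, 2c+1)}.

Suppose a cut splits a polygon of length ℓ into at most c + 1 shorter ones. Their total length is at most ℓ + 2c. If ℓ ≤ 2c + 1, the sum of the second terms decreases. Otherwise the sum of the factors (ℓ − 2c − 1)⁺ decreases, which outweighs all the second terms.

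Since f is linear up to a bounded error, adding any corner increases the sum of f over the polygons by O(1). Put

Φ = Σ_Z f(length of Z) + M(χ(S_i) + h) ≥ 0.

For a large constant M, every cut decreases Φ. Any other added corner, and the final changes of an operation, increase Φ by O(1). Adjustments at any level preserve it. So the number of cuts is linear in t plus the number of corners added by relieving, with constants depending only on c and h.

**Relieving.** A *group* is either a single face sector or all sectors of one vertex on one polygon. A group with loads d₁, d₂, … has potential

min( Σ(d_j − B)⁺, (Σd_j − 4B)⁺ ).

Let Ψ be the sum of these potentials and of the loads of all hidden nodes. Splitting a sector or a group does not increase Ψ, nor does making a node visible. For a group of at most four sectors, the second expression is the minimum. Hence adjustments preserve Ψ.

Consider relieving a sector of load d > 5B, and let σ be the first expression for its group. The potential is at least σ − 3B before and at most σ − d + B afterwards. It drops by at least d/5. At a hidden node it drops by d. So relieving adds at most 10/B corners per unit of potential.

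Corners of S_{i−1} contribute at most 2a to Ψ. The only other increase occurs when two polygons with a common vertex merge, and it is at most 2a each time. We show that this happens at most h times.

Cut the surface of the whole graph along S_i and call the pieces *regions*. The polygons are their boundary circles. An adjustment changes neither the connectivity nor the Euler characteristic of a region. The total Euler genus of the regions is therefore nonincreasing, and starts at most h.

Join two polygons if they share a vertex and a region. Let r be the number of polygons minus the number of components of this graph. Initially r = 0. It can increase, by at most one, only when a corner splits a polygon without splitting its region, and this lowers the genus of that region. Each merge in question decreases r. So there are at most h such merges, and relieving adds O(a/B) corners.

**Time.** An overload is detected by walking O(B) steps from a change. It is relieved in time linear in the load, by first marking corners and then updating pointers. Ψ pays for this.

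With no overloads, Γ_i has bounded degree, so the defects near a node can be enumerated in constant time. A new defect lies within bounded distance of a change. We therefore keep a queue of the nodes near changes. Every adjustment is followed by the addition of a corner, so there are O(t + a) changes. ∎

**Corollary 7.** *At all times |S_i| = O(2^{L−i}). The hierarchy takes amortized O(log n) time per operation.*

*Proof.* Let a_i be the maximum, over the phases of level i, of the number of corners present initially or added. Then a₀ = O(2^L). For B ≥ 4c₁, Lemma 6 gives a_i ≤ c₁2^{L−i} + a_{i−1}/4. By induction a_i = O(2^{L−i}), so each level takes amortized constant time per operation. ∎

## 4 Finding an optimal embedding at the top level

Let gain(i) be the largest increase in the number of faces obtainable by regluing S_i.

**Lemma 8.** *Suppose all levels are settled, and the current gluing γ arose from an optimal one by inserting or removing a band at corners of S_L. Then gain(i) = gain(i−1) for all i ≥ 1.*

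*Proof.* Clearly gain(i) ≤ gain(i−1). Apply Lemma 3 to N[S_{i−1}], and call the resulting optimal gluing γ*. Let X₀ be the set of hidden corners that are special or are crossed by a noose of a tube.

A noose is *hidden* if all its nodes are hidden. The visible nodes cut any other noose into *chords*. To *straighten* a run of consecutive nooses is to flip all of them, or all but the last, whichever number is even.

**Step 1: runs of hidden nooses are shorter than 26B².** A hidden vertex lies on at most 5B nooses of a chain, because the faces of the chain are distinct. Flipping 26B² consecutive hidden nooses would thus create a hidden face meeting more than 5B vertices. That would be a defect.

**Step 2: the shape of a component.** Consider a component of the hidden corners on the nooses of one tube. Unless it is a single corner, it consists of *pieces*, which are hidden nooses and chords with a hidden node. It meets an interval of nooses, and is connected through nodes shared by pieces of consecutive nooses.

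A noose has at most two pieces. If it has two, each contains just one hidden node, so a stretch of such nooses can only be traversed through a common node. We can therefore choose one piece on every noose of the interval so that consecutive pieces share a hidden node.

Each chosen chord is a flat patch. It divides a polygon Z of length ℓ into two arcs, one of which has length at most 4. Call the arc on the side facing the cap p its *back arc*.

Take two successive chosen chords and straighten any hidden nooses between them. With the at most one remaining noose they form a connected patch, which is flat. In the resulting plane graph, the chords are disjoint curves, and the front of the first is joined to the back of the second. So their back arcs are nested. Since the lengths are at most 4 or at least ℓ − 4, at most ten different back arcs occur.

Consider the chords with one given back arc. If a foot is a face sector, there are at most two of them. Otherwise both feet are vertex sectors. A chord with two corners then has just a face as its hidden node, so it is first or last in our sequence. All the others have the form α, F, t, F′, β, where α and β are fixed sectors of one vertex and F, t, F′ are hidden. They belong to consecutive nooses. Call such a run a *fan*. By the load bound it has at most 10B nooses.

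Different tubes meet only at ends of special corners. Hence each component of X₀ consists of O(1) corners, runs of hidden nooses and fans, with a bound depending only on k. In all it has O(B²) corners.

**Step 3: making the changes flat.** Straighten every maximal run of hidden nooses, and every fan with α = β or ℓ ≤ 8. Straightening a fan only exchanges intervals of α and β. So the changes within any one or two components of X₀ form an adjustment. Let γ₁ be the result of all these changes. It has the same polygons at level i and the same number of faces as γ.

Let X be the set of hidden corners of γ₁ that lie on unflipped nooses or contain a flag of a special corner. Then γ* agrees with γ₁ outside S_i ∪ X.

A component of X without feet shares no node with the rest of S_i ∪ X. Its regluing therefore changes the number of faces independently of everything else. It gains nothing, since undoing the last update in γ₁ gives an optimal gluing in which the same regluing is available. Restore γ₁ on these components in γ*, and remove them from X. The gluing γ* remains optimal.

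We claim that X is flat. In each remaining fan of at least twelve nooses, omit for now all but the first three and the last three. Every component then has at most c/2 corners, by the choice of c.

Straightening in other components of X₀ affects neither such a component nor the order of its feet. Since the level is settled, each component is flat, and so is the union of any two with nearby feet. Components with distant feet do not interlace. So the whole remaining set subdivides the polygons as plane graphs, and the foldings combine.

The omitted middle of a fan lies in the disc between two retained chords, so restoring it preserves planarity. To extend the folding, note that ℓ > 8 and that α and β are at distance 4 or 2.

- At distance 4, each chord must map onto the short arc between them. These maps agree on shared nodes, because any two consecutive chords form a flat patch.
- At distance 2, map the omitted faces to the sector between α and β. The vertex of each retained chord maps to α or β, and its faces map to neighbors of α or β. A hidden vertex lies on at most two nooses of the fan, so an omitted vertex is adjacent to at most one retained face. Map it to α or β accordingly.

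This proves the claim.

**Step 4: removing the hidden changes.** Put S′ = S_i ∪ X. Let Z be a polygon of N[S_i] of length ℓ. By Lemma 4, its subdivision contains a polygon P of N[S′] enclosed by no cycle shorter than ℓ.

Treat the vertex sectors of Z as distinct vertices. Suppose a vertex set T meets all paths of polygons and vertices from P to these sectors. The polygons reachable from P without passing T have a boundary containing a cycle around P of length at most 2|T|. Thus |T| ≥ ℓ/2. By Menger's theorem, vertex-disjoint paths join P to all vertex sectors of Z. Exchanging tails makes them noncrossing inside each polygon.

In the surface of γ*, take P together with thin strips along these paths. This is a drawing of Z. Doing so for every Z gives a gluing δ of N[S_i] with χ_δ(S_i) ≥ χ_{γ*}(S′). Flatness gives χ_γ(S_i) = χ_{γ₁}(S′). Therefore

gain(i) ≥ χ_δ(S_i) − χ_γ(S_i) ≥ χ_{γ*}(S′) − χ_{γ₁}(S′) = gain(i−1). ∎

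The hierarchy tracks χ. To obtain the genus we also need the number of components.

**Lemma 9.** *A graph of Euler genus at most g can be maintained under edge updates, and marking and unmarking of vertices, in deterministic amortized O(log n) time. In worst-case O(log n) time one can test whether two vertices are connected, or find a marked vertex in a given component if there is one.*

*Proof of Theorem 2.* We keep the gluing optimal between operations. To insert an edge, name one corner at each non-isolated end, run Section 3.2, and splice a band into these corners. This adds at most 2 to the Euler genus. To delete an edge, name the corners of its band, run Section 3.2, remove the band and close the gap at each end.

Then try all regluings of S_L and keep the best. There are O(1) of them by Corollary 7. By Lemma 8, gain(L) = gain(0), so the result is optimal.

The change in χ is the change in χ(S_L), and Lemma 9 gives the change in the number of components. So we know the Euler genus. If an insertion makes it exceed g, remove the band and restore the previous gluing of S_L. Only accepted edges are passed to Lemma 9. A neighbor query reads the mate of a flag. ∎

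## 5 Allowing insertions beyond the genus bound

We use the reduction of Eppstein et al. [5], with a refinement for components as in [10].

*Proof of Theorem 1.* Keep a subgraph P in the structure of Theorem 2, and call the other edges *pending*. A new edge starts as pending. After each update, try to move pending edges into P until one is rejected or none remain. Each edge moves at most once, so this takes amortized O(log n) time. If none remain, P is the whole graph. Otherwise a subgraph has Euler genus above g.

For g = 0, mark the ends of pending edges and use the following rule instead. For each end x of the updated edge, keep trying pending edges at marked vertices of the component of x in P. Stop at a rejection or when that component has no marks.

Now every marked component of P has a pending edge that makes it nonplanar. Every unmarked component of P is a planar component of the whole graph. Lemma 9 distinguishes the two cases. ∎

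## 6 Maintaining the components

*Proof of Lemma 9.* We use the same phases and a new large constant B. Let H₀ be the input graph. For i ≥ 1, the edges of H_i are internally disjoint paths of *kept* edges of H_{i−1}. Two vertices of H_i are connected in H_i exactly when they are connected in H_{i−1}. Their component has a mark in H_i exactly when it has one in H_{i−1}.

Apart from the update itself, each H_i changes only by *refinements*: adding an isolated vertex, a pendant edge, an edge inside a component or a mark, and subdividing an edge. Level i processes the refinements of H_{i−1} one at a time. At the start of a phase it receives all of H_{i−1} in this form.

**One level.** Partition H_{i−1} into *clusters*, each spanned by a tree rooted at its *center*. The subtree of a child of a center is a *branch*. Its *volume* is the sum of its degrees.

An isolated vertex starts a cluster. A pendant vertex, or a vertex subdividing a tree edge, joins the tree it is attached to. Every non-tree edge is *owned* by one end. A vertex subdividing it becomes a child of the owner and owns the other half.

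To *reach* x, add its center to H_i if absent, keep the tree path to x, and make x a vertex of H_i. This takes at most three refinements. To *split* at z, reach z and the top vertex of its branch, and detach both from their parents. They become centers and own the detached edges. The old branch ceases to exist.

When a branch exceeds volume 2B, split at a deepest vertex whose subtree has volume above B.

For each pair of adjacent clusters, list the edges between them. One of these, the *representative*, is kept and has both ends reached. Each cluster also lists its marked vertices. If it has any and its center is in H_i, one of them is reached and marked in H_i. A split refiles O(B) items and supplies missing representatives. Reaching precedes splitting, so a new representative joins vertices already connected in H_i.

Before an edge update, make both ends centers and reach them, at all levels. An edge inserted during the phase is kept and is not listed. Before removing a representative edge or mark, choose a replacement from its list if possible. These rules maintain the invariants.

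For a query, repeatedly replace a vertex by its center at the next level. If that center is absent from H_i, its cluster is an entire component of H_{i−1}. Otherwise we arrive in H_L and search it.

**Size.** Consider t operations and a incoming refinements in a phase. Let H* be the final H_{i−1}, with the edges deleted during the phase restored and those inserted during the phase omitted. It is a topological minor of the graph at the start of the phase. Its simple minors therefore have linearly many edges.

A split caused by volume lowers Σ(volume − B)⁺ by at least B. So there are O(t + a/B) splits, and O(t + a/B) centers in H_i. Representatives remain representatives until removed, and they represent distinct pairs of clusters, or distinct clusters in the case of marks. Hence level i produces O(t + a/B) refinements, with a constant independent of B. As in Corollary 7, H_i has size O(2^{L−i}).

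**Time.** Edges of H_i are paths of length O(B). Every step thus takes constant time, except for finding the list of a pair of centers.

Store every pair that occurs in the phase in the adjacency structure of Brodal and Fagerberg [2]. On graphs of bounded arboricity, it supports insertions in amortized constant time and lookups in constant time. It remains to show that any set X of centers spans O(B|X|) stored pairs.

A pair first stored at a split contains a new center, and there are O(B) such pairs per center. All other pairs are first stored when an edge arrives.

Form a forest in which the children of a center are all branches it ever had, and the children of a branch are the centers created by splitting it. A branch of a center in X is *dirty* if it has a descendant in X. There are at most |X| dirty branches. Each is touched during its life by O(B) arriving edges or their subdivisions.

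Contract each r ∈ X in H* together with all vertices that end up in, or below, its non-dirty branches. These sets are disjoint. They are connected, because the ownership rule keeps subdivisions of their connecting edges inside them. An edge that arrives between two clusters with centers in X, and touches no dirty branch, becomes an edge between those centers in this minor. Such edges account for O(|X|) pairs. ∎

## 7 Proving the re-embedding lemma

### 7.1 Planar systems

Let η and η′ be planar gluings of a connected system. Cycles and walks refer to the vertex-face graph of η. A cycle is *short* if it has length 2, or has length 4 and does not bound a band. The following is Tutte's argument on peripheral cycles [20].

**Lemma 10.** *If no short cycle passes through a vertex of a face F of η, then η′ contains all corners of F after some bands are reflected.*

*Proof.* F meets no vertex twice. Disregard the bands incident to F. The other polygons form at most one V(F)-bridge. Otherwise, a second bridge lies behind a stretch of the boundary of the first that runs along one face F′, between vertices x and y of F. The cycle x, F′, y, F, or x, F′ if x = y, separates the bridges and is short.

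In η′, follow the sectors of F and cross each of its vertices by a chord. This is a simple closed curve, and the bridge lies on one side. Reflect the disregarded bands to that side. The other side is then a face. ∎

A maximal noncrossing family of short cycles cuts the sphere into *parts*, which form a tree. The *core* of a part is obtained by replacing everything behind each of its 4-cycles by a band, and deleting everything behind each of its 2-cycles.

Each side of a 4-cycle contains a path between its two vertices. Drawing the new bands along these paths shows that η′ also induces a planar gluing of the core. By maximality, the core has no short cycle. Lemma 10 gives:

(∗) *The two gluings of a core agree up to reflecting bands.*

**Lemma 11.** *Let p and q be polygons bounded by cycles of length 2 or 4. If they share a face in η′, then η has a chain from p to q.*

*Proof.* A closed walk is *odd* if it crosses a curve from p to q an odd number of times. Two faces are *adjacent* if they lie on a common odd closed walk of length 4. We use two facts.

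- (a) If F, s, F′, t is odd, every face meeting s and t is adjacent to F or F′. Its walk from s to t has odd union with one of the two given walks.
- (b) If a 2-cycle x, F is odd, every face at x is adjacent to F. Such a cycle exists whenever x separates p from q, in the boundary of the {x}-bridge of p.

**A sequence of adjacent faces.** List the boundary of p, the cycles of the family separating p from q, and the boundary of q. Let Z, Z′ be consecutive in this list. Let T be the attachments of the V(Z)-bridge of p, and T′ those of the V(Z′)-bridge of q.

If the core between Z and Z′ is empty, they are 2-cycles at one vertex and (b) applies. Otherwise, the common face of p and q in η′ lies in a face of this core that meets all of T ∪ T′. By (∗), some face of η does too. By (a) and (b), it is connected by adjacencies to the faces of both Z and Z′.

So there is a sequence F₀, …, F_m of successively adjacent faces from p to q. Take a shortest one. Choose odd nooses C_j through F_{j−1} and F_j, in general position, with the fewest crossings in total. Two segments in one disc cross at most once. Each noose is simple, since a crossing of its two vertex segments could be smoothed. By (a) and minimality of m, no three nooses share two vertices.

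**Disjointness.** Suppose C_a and C_b cross, with a < b. They cross at least twice and share at most one face, so they cross in a vertex x.

Assume first that an odd 2-cycle O joins x to one of their faces. By (b) and minimality, b = a + 1, this face is F_a, and no other noose enters x or F_a. The earlier faces and nooses connect F_{a−1} to p while avoiding O. Likewise F_{a+1} is on the side of q. Replace the two nooses by parallel copies of O, pushing a small finger from x into F_{a−1} and F_{a+1} respectively. They now cross nothing, a contradiction.

Otherwise neither noose visits x twice, so a second crossing lies in another disc. If it lies in the common face, the two arcs from x to it that cross one corner have even union. If it lies in another vertex, the arcs through F_{a−1} and F_b have even union, since these faces are not adjacent. Then F_{a−1} is adjacent to F_{b−1}, so b = a + 1 and the two arcs through F_a have even union.

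In both cases we have two arcs with even union that visit the same face. Exchanging them removes two crossings, again a contradiction. ∎

### 7.2 Reducing to planar bridges

In the rest of this section, constants depend only on h.

Choose an optimal gluing γ′ sharing as many corners with γ as possible, and let D be the other corners of γ. Every component of N[D] is nonplanar in γ, so there are at most h of them. Treat each separately and call it N. Both gluings have Euler genus at most h, and

(†) *no optimal gluing of N shares a corner with γ.*

**Lemma 12.** *Let U be a connected set of polygons sharing at most two vertices with the others. Suppose U has a planar gluing that contains all γ-corners within U, and in which one face meets every shared vertex at a corner not in γ. Then U shares exactly two vertices and has no γ-corner within it.*

*Proof.* If U shares two vertices, erase it from γ′ and draw its planar gluing along a former path of U between them. This preserves optimality and restores every γ-corner within U. If it shares one vertex, draw it there so as to restore a γ-corner between U and the rest. If it shares none, γ is planar. Apply (†). ∎

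To *divide* a polygon is to cut it in two along a chord between face sectors. This increases the genus of neither gluing.

**Lemma 13.** *Make at most b divisions and let |W| ≤ b, where b ≥ 1. There are O(b) W-bridges. In each of γ and γ′, only O(b) corners join different bridges.*

*Proof.* Let S be the set of these corners in one of the gluings. Each bridge, with its own corners, vertices and faces, forms a subsurface. The boundary circles of these subsurfaces are the polygons of N[S]. This system has at most b vertices, and hence at most b components. By the genus bound, O(b) circles belong to bridges that are not discs.

Every face of N[S] has at least two corners, so Euler's formula gives

Σ_P (size(P) − 2) ≤ 2(b + h).  (1)

Take γ first. By Lemma 12, a disc bridge without divided polygons has boundary size at least 2, and is a single band if the size is 2. Also by Lemma 12, no two such bands bound a face. By (1), all other polygons of N[S] have total size O(b).

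Thus N[S] has at most |S|/2 + O(b) polygons and |S|/3 + O(b) faces. Euler's formula gives |S| = O(b). This bounds the number of bridges, and (1) then bounds |S| for γ′. ∎

We use three standard facts.

- A graph of sufficiently large treewidth embedded with bounded Euler genus contains an arbitrarily large wall in a disc bounded by its outer cycle [17, 19].
- A graph of bounded treewidth embedded in a fixed surface other than the sphere has a noncontractible simple closed curve that meets it only in a bounded number of nodes [18].
- In a graph of treewidth w, a family of connected subgraphs with at most j disjoint members is hit by j(w + 1) nodes [17].

Let J be the graph obtained by replacing each polygon with a path, its *spine*. The spine has one node for each vertex sector, in order, joined to that vertex. Both gluings embed J, and in both of them each spine lies along a single face.

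**Lemma 14.** *J has bounded treewidth.*

*Proof.* Otherwise the surface of γ contains h + 1 disjoint discs, each containing a large wall. In each disc, take the polygons lying entirely inside it, and their component containing the middle of the wall. Euler genus adds over disjoint subsystems, so one of these systems, Y, is planar in γ′ too.

Take a face F in the middle of its wall. A short cycle through a vertex of F stays within a bounded number of bricks, where Y coincides with N. Its inside would contradict Lemma 12. So Lemma 10 applies to F in Y. All polygons at the vertices of F belong to Y, and we obtain a contradiction to (†). ∎

**Lemma 15.** *After O(1) divisions, there is a set W of O(1) vertices such that every W-bridge has planar gluings η and η′ with only O(1) corners outside γ and γ′ respectively.*

*Proof.* Cut the surface of γ along at most 2h bounded noncontractible curves, until all components are planar. Where a curve meets a spine node, divide the polygon on both sides of that node. Where it meets a vertex, split the vertex into *copies*. Do the same for γ′.

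Let W₀ contain the O(1) split vertices of both gluings. A vertex of W₀ that is not split in one gluing counts as one copy there. For each gluing we select further nodes of J − W₀.

First, planarity allows at most two disjoint connected subgraphs adjacent to three given copies. Select O(1) nodes hitting all such subgraphs.

Second, for two copies of one vertex, consider the connected subgraphs adjacent to both. Orient each bag of a tree decomposition toward one that it misses. This shows that either a bag hits all of them, or an adhesion set separates two of them. Select that bag or set.

Add the selected vertices to W₀ to obtain W, and divide at the selected spine nodes. Each W-bridge Y meets at most two copies in each split gluing.

If these are copies of one vertex, the second selection provides a path between them that otherwise avoids Y. They therefore share a face of Y and can be merged through it. This gives a planar gluing of Y. Its new corners occur only at the splits and where other bridges were removed. Lemma 13 bounds their number. ∎

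### 7.3 Finding the tubes

*Proof of Lemma 3.* Fix one of the O(1) bridges Y from Lemma 15. *Mark* its divided polygons and those with a flag in a corner of η∖γ or η′∖γ′. There are O(1) marks. Form the tree of parts for η, as in Section 7.1.

**Each part has O(1) corners.** By Lemma 12, both sides of every short cycle contain a mark. So the tree has O(1) leaves, and each part has O(1) bounding cycles.

Apply Lemma 13 to W together with the vertices of these cycles. It shows that all but O(1) corners in the two gluings of the core belong to γ and γ′ respectively. By (∗) and (†), the core has O(1) corners, and hence so does the part.

It remains to treat O(1) paths of parts without marks or branching.

**Annuli common to both gluings.** Let Z₁, …, Z_r be the cycles along one such path. Replace its two outer sides by caps p and q, drawn along paths as for cores, or at a vertex for a 2-cycle. We obtain two planar gluings, still called η and η′. By Lemma 13, only O(1) of their corners are *false*, meaning that they are not corners of γ and γ′ respectively.

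Let B_j be the V(Z_j)-bridge of q. Let A_j be the bridge of p with respect to the attachments of B_j, and let T_j be the attachments of A_j. The sets B_j decrease with j, so the sets A_j increase.

By Lemma 12, a V(Z_j)-bridge containing neither cap has no corner within it. By Lemma 13, these bridges have O(1) corners in total. The set A_j differs from the p-side of Z_j only in such bridges. Hence A_{j+1}∖A_j has O(1) corners.

Every T_j-bridge attaches to all of T_j. This holds by construction for the bridges of p and q, and by Lemma 12 for the rest. If |T_j| = 1, there are no other bridges. Consequently, in any planar gluing, A_j has a single run of sectors at each vertex of T_j. It is bounded by a simple curve through exactly these vertices.

Discard the O(1) differences A_{j+1}∖A_j that meet false corners. The rest form O(1) sets U = A_{j′}∖A_j. Each lies in an annulus in both η and η′, with *terminals* T = T_j and T′ = T_{j′} on its boundary curves.

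If one vertex separates T from T′ in U, divide U there into two such annuli. We may thus assume that there are at most three terminals, or two disjoint T–T′ paths. If T = T′, then U has O(1) corners by Lemmas 12 and 13, and we discard it.

**Redrawing an annulus.** Consider the strips of faces of η′ that run through the annulus from one boundary to the other. There are at most two. Remove them and the terminal discs. Since U meets no false corner, what remains embeds in the surface of γ′.

*No strip.* What remains is an annulus, or a disc with boundary order t, s, t′, s if T and T′ share s. The annulus of η without its terminal discs has the same form. Redraw U as in η. No corner within U then differs from γ.

*Two strips.* U consists of at most two sets with two terminals each. For each set, the rest of the capped system joins its terminals. By Lemma 12, U has O(1) corners, and we discard it.

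*One strip.* What remains is a disc. Replace the two sides of the annulus by caps. They share a face in η′, so Lemma 11 gives a chain in η, making U a tube. Flipping the whole chain puts U in a disc with its terminals on the boundary.

The terminals have the same cyclic order on these two discs, up to reflection. This is trivial for at most three terminals. For four, take the two disjoint paths and make them noncrossing inside polygons. Their ends determine the order in both discs. Redraw U in the surface of γ′ using the flipped gluing.

Each redrawing preserves optimality and leaves the corners within the other annuli unchanged. Perform all of them. Declare special the O(1) corners of D that are not within a redrawn set, and the corners on the first and last noose of each chain. This gives the statement of Lemma 3. ∎

## 8 Conclusion

For every fixed g, the amortized complexity of testing Euler genus at most g under edge updates is Θ(log n), and an optimal embedding can be maintained within the same time.

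Two questions are not answered here. Settling a level can take many steps in one operation, so we obtain no worst-case O(log n) update bound. Also, our adjustments ignore orientability, so the algorithm does not distinguish, for example, embeddability in the torus from embeddability in the Klein bottle.
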